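# Dynamic Edge Connectivity without Expanders: Deterministic, Exact, and Polylogarithmic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study minimum $s$–$t$ cuts of size at most $c$ in a graph undergoing edge insertions and deletions. The fastest known algorithms are based on expander decomposition and pruning. They take $n^{o(1)}$ time per operation and require $c=(\log n)^{o(1)}$.

We give a deterministic algorithm with amortized update and query time $(c\log n)^{O(1)}$, for every $c$. A query may name any pair of vertices, and the answer is exact. More generally, a query may name a set of terminals and receive a small graph that preserves all cuts of size at most $c$ between them.

No deterministic nearly linear time expander decomposition with polylogarithmic loss is known, and our algorithm does not compute one. We replace expanders by small connected sets of several colors. A small cut can damage these sets, but it cannot damage every color.

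## 1 Introduction

Let $\lambda(s,t)$ be the least number of edges whose removal separates $s$ from $t$. In the *dynamic edge connectivity* problem, a graph changes by edge insertions and deletions, and a query asks for $\lambda(s,t)$ if it is at most a threshold $c$. Problems of this kind are a main application of the expander decomposition and pruning of Saranurak and Wang [SW19]. The first open problem in that paper is to derandomize the decomposition, in order to obtain deterministic dynamic connectivity algorithms.

Two obstacles keep such algorithms from polylogarithmic time. First, the known deterministic decompositions lose a superlogarithmic factor, $n^{o(1)}$, in time or in quality [CGL+20]. Second, the decompositions are stacked in a hierarchy, and the number of changes caused by an update is multiplied at each level.

We fix some notation. Graphs are undirected and may have parallel edges. The number $m\ge c$ is an upper bound on the number of vertices plus edges, and $\mathrm{poly}$ stands for $(c\log m)^{O(1)}$. For a vertex set $Y$, let $\partial Y$ be the set of edges leaving $Y$ and let $\delta(Y)=|\partial Y|$. A *cut* is a bipartition of the vertices, possibly with an empty side. It is *small* if at most $c$ edges cross it.

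A *summary* of $(G,T)$, where $T\subseteq V(G)$, is a graph obtained from $G$ by contracting edges, with the following property. For every small cut of $G$, some cut of the summary has no more edges and puts each vertex of $T$ on the same side as before. Every cut of a summary is also a cut of $G$. The definition immediately gives the following.

**Observation 1.1.** Suppose $T_Y\subseteq Y$ contains $T\cap Y$ and all ends in $Y$ of edges of $\partial Y$. Replacing $G[Y]$ by a summary of $(G[Y],T_Y)$ gives a summary of $(G,T)$. A summary of a summary is a summary.

It is therefore natural to maintain nested sets with small boundaries, each with a summary. The difficulty is that a large expander or grid cannot be built from a few such sets at a time. Some set will have a huge number of children, and we must summarize it without reading them.

### 1.1 Previous Work

Holm, de Lichtenberg and Thorup [HLT01] decide whether $\lambda(s,t)\ge1$ and whether $\lambda(s,t)\ge2$ in deterministic polylogarithmic amortized time. To our knowledge, no published algorithm does so for $\lambda(s,t)\ge3$ in general graphs.

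The closest result is that of Jin and Sun [JS21]. They obtain deterministic $n^{o(1)}$ worst-case time for $c=(\log n)^{o(1)}$, by combining expander pruning with the vertex sparsifiers of Chalermsook et al. [CDK+21]. Our summaries are a variant of these sparsifiers; see also Liu [Liu23]. Recent work on small *global* minimum cuts [LEC26] also goes through a dynamic expander decomposition and pays its $n^{o(1)}$ factor.

Meierhans and Probst Gutenberg [MP25], and the same authors with Yeh [MPY26], avoid the multiplication of changes for connectivity, minimum spanning forests and 2-edge connectivity. Their algorithms have polylogarithmic worst-case time but are randomized.

### 1.2 Our contribution

**Pairwise cuts.** Our main result removes both obstacles for amortized time, with polynomial dependence on $c$.

**Theorem 1.2.** There is a deterministic algorithm that preprocesses a graph in $m\cdot\mathrm{poly}$ time and supports the following operations in $\mathrm{poly}$ amortized time: insert an edge, delete an edge, and, given $s$ and $t$, return a minimum $s$–$t$ cut or report that $\lambda(s,t)>c$.

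For simple graphs the time is polylogarithmic whenever $c$ is, and it is $n^{o(1)}$ whenever $c=n^{o(1)}$.

**Vertex sparsifiers.** Theorem 1.2 is the case $|T|=2$ of the following.

**Theorem 1.3.** Given any $T\subseteq V$, the same data structure returns a summary of $(G,T)$ of size $(c|T|)^{O(1)}$ in amortized time $|T|^{O(1)}\cdot\mathrm{poly}$. Components that do not meet $T$ are omitted.

We do not derandomize expander decomposition itself, and unlike [JS21] our bounds are amortized.

**Ideas from earlier work.** We use greedy tree packing [TK00, Tho07] and the cut covering lemma of Kratsch and Wahlström [KW20], as derandomized by Koana and Kumabe [KK26]. Our local flows follow [OZ14, HRW17] and the trimming step of [SW19]. Processing updates in nested batches follows [NSW17, JS21]. Rebuilding the top of a hierarchy while keeping boundaries well linked is in the spirit of dynamic treewidth [KMN+23, Kor25], and our linking step is a well-linked decomposition as in [Räc02, Chu12]. The new part is the certificate of Section 3 and the way it is maintained.

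## 2 Overview

The *state* of the algorithm is a forest of nested vertex sets, called *bags*, together with a certificate. Each bag has $\mathrm{poly}$ boundary edges and stores a summary. The ends of the edges between the roots of the forest are called *ports*.

The certificate ties each port, by paths of low congestion, to small connected sets called *cores*, one of each of $J$ colors. For each color, an auxiliary graph on the cores records which cores are tied to adjacent ports. Given a small cut, there is a color none of whose cores is split, and the cut crosses few edges in the auxiliary graph of that color. So it cannot split a highly connected part of that graph. This confines small cuts to a few places, which local flows can find.

Ports that the certificate does not yet cover are *loose*. We write $U$ for the set of loose ports and call the state *clean* if $U=\emptyset$. Section 3 defines *valid* states. The state changes in *phases*, and the three theorems below hold as long as it results from at most $R=\Theta(\log^2m)$ phases.

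**Theorem 2.1 (Opening).** Given a clean valid state and a batch of $k$ edge updates, one phase produces a valid state for the new graph with $|U|\le k\cdot\mathrm{poly}$, in time $k\cdot\mathrm{poly}$. The same phase can turn any $k$ prescribed vertices into singleton roots.

**Theorem 2.2 (Halving).** Given a valid state, two phases produce a valid state with at most $|U|/2$ loose ports, in time $|U|\cdot\mathrm{poly}$.

**Theorem 2.3 (Query).** Given a valid state in which every vertex of $T$ is a singleton root, we can compute the summary of Theorem 1.3 in time $(|T|+|U|)^{O(1)}\cdot\mathrm{poly}$.

Halving only adds to the certificate. Old paths stay in it even when they are buried inside new bags. This is why changes do not multiply from one phase to the next.

> **Algorithm 1: Apply(batch)**
> Run the opening step on the batch.
> While $U\ne\emptyset$, run the halving step.

**Proof of Theorems 1.2 and 1.3.** Replace each vertex $v$ by a path consisting of a fixed head, which represents $v$, and one vertex for each edge at $v$. Join consecutive vertices by $c+1$ parallel edges. No small cut splits such a path. The degrees are now $O(c)$, and an update becomes $O(c)$ updates on a fixed pool of $O(m)$ vertices. From now on $G=(V,E)$ is this graph.

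The edgeless graph has a trivial clean state. Algorithm 1 handles $k$ updates in $k\cdot\mathrm{poly}$ time and $O(\log m)$ phases. We preprocess by applying one batch that inserts all edges.

After $i$ updates, the state is the result of further batches whose sizes are the powers of two in the binary expansion of $i$, in decreasing order. When $i$ is incremented, we undo the batches involved in the carry and apply their net effect, together with the new update, as one batch. After $m$ updates we start again from scratch. Each update belongs to $O(\log m)$ batches, and every state results from $O(\log^2m)$ phases.

To undo a batch we reverse a log of its steps. The dynamic forest structures of Section 3.1 are restored by inverse updates, so their amortized bounds remain valid.

For a query, we apply Theorem 2.1 to the vertices of $T$, apply Theorem 2.3, and undo. For $T=\{s,t\}$ we then compute a minimum cut in the summary. ∎

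## 3 The Certificate

### 3.1 Preliminaries

We use five deterministic tools.

**(F1) Dynamic forests** [HLT01]. Connected components and minimum spanning forests can be maintained in polylogarithmic amortized time. Within the same time we can find a marked vertex in a given component.

**(F2) Cut covering** [KW20, KK26]. Given a digraph and a vertex set $X$, one can find in polynomial time a set of $|X|^{O(1)}$ vertices that contains a minimum $(A,A')$-vertex cut for all $A,A'\subseteq X$. Here a cut may contain vertices of $A\cup A'$. Consequently, if every component of a graph $K$ meets $T$, a summary of $(K,T)$ of size $(c|T|)^{O(1)}$ can be computed in polynomial time (Appendix A).

**(F3) Sparse cuts** [LR99]. For nonnegative vertex weights $w$, the minimum of $\delta(S)/\min(w(S),w(\overline S))$ can be approximated within a logarithmic factor in polynomial time.

**(F4) Explicit expanders** (see [CGL+20]). There is a constant $d$ such that, on any number of vertices, one can construct in polynomial time a connected graph of degree less than $d$ in which every set $S$ has $\Omega(\min(|S|,|\overline S|))$ leaving edges.

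**(F5) Loads** [TK00, Tho07]. A vertex set $C$ of a multigraph $M$ is *$\theta$-strong* if every partition of $C$ into $k$ parts is crossed by at least $(k-1)/\theta$ edges. The maximal $\theta$-strong sets partition the vertices, and among any $g$ of them at most $g/\theta$ edges join different sets.

The *ideal load* $\ell^*(e)$ is the least $\theta$ for which both ends of $e$ lie in one $\theta$-strong set. Loops have ideal load $0$. Adding edges never increases an ideal load.

For any $\zeta\in(0,1)$ one can maintain *loads* $\ell(e)$, determined by $M$ and a fixed order of its edges, with $|\ell(e)-\ell^*(e)|\le\zeta$. An edge update takes $(\zeta^{-1}\log|M|)^{O(1)}$ amortized time and changes at most that many loads in the worst case (Appendix A).

**Parameters.** We choose the following in order, with sufficiently large constants. Let $\Lambda=\Theta(\log m)$, and let $R=\Theta(\Lambda^2)$ be a power of two that exceeds the number of phases. Put

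$$q=\Theta(R\Lambda^2),\qquad c_1=c(1+dqR),\qquad J=c_1R\Lambda+1,\qquad \rho=\Theta(J^2R\Lambda),$$

$$c_2=9R^2\Lambda\rho\,c_1,\qquad \tau=2(dRc_2+Rc_1)+2,\qquad W=\Theta(J\tau),\qquad Q=\Theta(R\tau),$$

$$B=\Theta(W+JQ),\qquad \zeta=\frac1{2(B+1)R\tau}.$$

All of these, and $1/\zeta$, are $\mathrm{poly}$. We may therefore assume that $\Lambda\ge4\ln B$ and that $\Lambda\ge2+\log_2(2|E|)$.

We also keep a threshold $\theta$. It starts at $1/\tau$ and grows by $2\zeta(B+1)$ in each phase, so that always $1/\tau\le\theta\le2/\tau$.

### 3.2 Bags and Blocks

A *bag* is a vertex set that induces a connected subgraph. The bags form a forest. Its leaves are the singletons and have level $0$. Every other bag has a level in $\{1,\dots,R\}$ and is the disjoint union of its children, which have smaller levels. A newly formed bag takes the number of the current phase as its level.

A bag $Y$ stores $\partial Y$, where $|\partial Y|\le B$. It also stores a summary of $G[Y]$ for the ends of $\partial Y$, of size at most $\kappa=(cB)^{O(1)}$.

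For each level we use (F1) to maintain the components of $G$ minus the boundaries of the bags of that level. Each such bag is a component, and we mark one of its vertices. So we can list the bags containing a vertex in $\mathrm{poly}$ time. The children of a bag are not listed explicitly.

A bag $Y$ is *linked* if every cut of $G[Y]$ with $k\le c$ edges has a side containing the ends of at most $qk$ edges of $\partial Y$.

A linked root can be made into a *block*. The block has one *port* for each edge of $\partial Y$, located at the end of that edge in $Y$. Its ports are joined by a graph from (F4), whose edges are the *inner links* of the block.

A block may outlive its bag. When a bag is split, its block remains, and we record the block at every piece, along with all blocks already recorded at the bag. A block is destroyed only when the opening step touches one of its vertices. Hence the subgraph induced by an existing block has not changed since its creation. All blocks containing a vertex $v$ are recorded at bags containing $v$.

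Between phases all roots are blocks. The *port graph* $H$ has the ports of the roots as its vertices. Its edges, called *links*, are the inner links of the roots and one *outer link* for each edge of $G$ between two roots. We identify an outer link with its edge of $G$. The graph $H$ has degree at most $d$, and the neighbors of a port can be found in $\mathrm{poly}$ time.

### 3.3 Cores, Tethers and Witnesses

The certificate consists of *objects* of three kinds. Each has a color $j\in\{1,\dots,J\}$. An object is created in the port graph of some phase and is kept when that graph changes.

- A *core* is a connected subgraph of the port graph.
- A *tether* from a port $p$ is a path starting at $p$. It ends either in a core of the same color, or at the start of an older tether of the same color, which is its *parent*. Following parents leads to *the core of the tether*.
- A *witness* consists of a link and two tethers of the same color, one from each end of the link.

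The multigraph $M_j$ has the cores of color $j$ as its vertices. Each witness of color $j$ is an edge between the cores of its two tethers. We maintain the loads of every $M_j$ by (F5).

An object *uses* the ports and links that occur in it. A tether also uses everything used by its parent or its core, and a witness uses everything used by its tethers. The ports and links used by an object form a connected graph.

An object is *inside* a vertex set $Z$ if every block whose ports it uses is a subset of $Z$. Let $M_j[Z]$ consist of the cores and witnesses of color $j$ inside $Z$.

To *sever* an edge $e$ is to remove every object that uses the link $e$, or uses a port of a block containing both ends of $e$. Severing is always temporary.

**Lemma 3.1.** Sever all edges that cross a partition of $V$. Exactly the objects inside a single part remain. In particular, $M_j$ becomes the disjoint union of the graphs $M_j[Z]$ over the parts $Z$.

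*Proof.* An object inside a part uses no crossing edge and no block containing one. Conversely, blocks induce connected subgraphs, so each block used by a remaining object lies in one part. These blocks are joined by outer links that do not cross the partition. ∎

When objects are removed, we call a vertex *disturbed* if it is the location of the start of a removed tether, or of an end of the link of a witness that is removed or whose load changes.

### 3.4 Valid States

A port is *settled in $Z$* if it has a designated tether of each color and all of them are inside $Z$. A link between two such ports is *good in $Z$* if, for each $j$, the link and the two designated tethers form a witness whose ideal load in $M_j[Z]$ is at most $\theta$.

**Definition 3.2.** A state is *valid* if the bags and blocks are as in Section 3.2 and the following hold.

1. Every non-leaf bag $Z$ lists $\mathrm{poly}$ *special* children. They include every child that is not a block or that contains an end of $\partial Z$. The other children are *ordinary*. All ports of ordinary children are settled in $Z$, and all links between such ports are good in $Z$.
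2. The set $U$ of loose ports is listed. All other ports of $H$ are settled in $V$, and all links between them are good in $V$. We simply call these ports *settled*.
3. The certificate is sparse:
   - (a) Each vertex lies in at most $R$ blocks.
   - (b) Each core has at most $dQ$ ports. Each port or link lies in at most $R\Lambda$ cores.
   - (c) In each color, a link lies on the paths of at most $R\Lambda\rho$ tethers, and a port is an end of $\mathrm{poly}$ such paths.
   - (d) Each tether has at most $9R$ descendants, including itself.
   - (e) Each tether belongs to at most $dR$ witnesses. In each color, a link belongs to at most $R$ witnesses.

By condition 3, only $\mathrm{poly}$ objects use a given port or link, and we can find them through back pointers. So severing an edge, or removing all objects that use a block, takes $\mathrm{poly}$ time and disturbs $\mathrm{poly}$ vertices.

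## 4 Computing Summaries

In this section $Z$ is a non-leaf bag and $T$ is the set of ends of $\partial Z$ in $Z$. We also allow $Z=V$ with $T$ as in Theorem 2.3. In that case the children are the roots, and a root is special if it has a loose port or meets $T$.

### 4.1 Small Cuts Have Few Exceptions

A *region* is a connected component of the subgraph induced by the union of the ordinary children.

**Lemma 4.1.** Given a small cut of $G[Z]$, we can assign a side to each region so that at most $c+c_2$ ordinary children contain a vertex that is not on the side of its region.

*Proof.* Consider only edges, blocks and objects inside $Z$. A link is *crossed* if its ports are located on different sides.

At most $c$ outer links are crossed. A block containing $k$ cut edges is linked, so one side has at most $qk$ of its ports, and at most $dqk$ of its inner links are crossed. Each cut edge lies in at most $R$ blocks. Hence at most $c_1$ links are crossed.

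At most $c_1R\Lambda<J$ cores contain a crossed link. Fix a color $j$ that has no such core. Each core of color $j$ is connected, so all of its ports lie on one side.

A tether of color $j$ is *wrong* if its starting port and its core lie on different sides. The path of a wrong tether, or of one of its ancestors, contains a crossed link. By 3(c) and 3(d), there are at most $c_1\cdot R\Lambda\rho\cdot9R=c_2$ wrong tethers.

If a witness joins cores on different sides, then its link is crossed or one of its tethers is wrong. By 3(e), the number of such witnesses is at most

$$Rc_1+dRc_2<\tau/2\le1/\theta .$$

Therefore no $\theta$-strong set of $M_j[Z]$ has cores on both sides.

The ports of a region are connected by good links. So the cores of their designated tethers of color $j$ all lie on one side, which we assign to the region. A region without ports is a single child, and we assign it the side of any of its vertices.

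An ordinary child with a vertex on the other side either contains a cut edge or has a port with a wrong tether. There are at most $c+c_2$ such children. ∎

### 4.2 Trimming the Regions

**Lemma 4.2.** Suppose $Z$ has $a$ special children and the summaries of all its children are known. A summary of $(G[Z],T)$ of size $(c|T|)^{O(1)}$, without the components that miss $T$, can be computed in time $(a+1)^{O(1)}\cdot\mathrm{poly}$.

*Proof.* Let $K$ be $G[Z]$ with every child replaced by its summary. By Observation 1.1, $K$ is a summary of $(G[Z],T)$. We do not construct $K$, but we can list the edges at any of its vertices in $\mathrm{poly}$ time.

Let $K'$ be the subgraph of $K$ formed by the ordinary children. Let $P_0$ be the set of its vertices that are adjacent to special children, so $|P_0|\le aB$. Put $r=\kappa(c+c_2)$, and choose $P\supseteq P_0$ in $K'$ to minimize

$$2r\,\delta_{K'}(P)+|P|.$$

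This is a minimum cut problem in which $P_0$ is the source, edges have capacity $2r$, and every other vertex is a sink of capacity one. The flow value is at most $2r\,\delta_{K'}(P_0)\le a\cdot\mathrm{poly}$. A search for an augmenting path stops at the first unsaturated sink, so it scans only $P_0$ and saturated vertices. Thus we find $P$ within the time bound, and $|P|\le a\cdot\mathrm{poly}$.

We claim that contracting every component of $K'-P$ gives a summary of $(K,T)$. Take a small cut of $K$. Assign sides to the regions by Lemma 4.1, and let $S$ be the set of vertices of $K'$ that are not on the side of their region. Then $|S|\le r$, and the cut has exactly $\delta_{K'}(S)$ edges in $K'$.

The choice of $P$ gives $\delta_{K'}(S\cup P)\ge\delta_{K'}(P)-\frac12$. By integrality, $\delta_{K'}(S\cup P)\ge\delta_{K'}(P)$. Submodularity now gives

$$\delta_{K'}(S\cap P)\le\delta_{K'}(S).$$

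Move each vertex of $S\setminus P$ to the side of its region. The number of cut edges in $K'$ does not increase. No other edge is affected, because $P_0\subseteq P$. No terminal moves, because terminals lie in special children. Afterwards no component of $K'-P$ is split, which proves the claim.

All edges of the contracted graph lie in or are incident to special children, or are incident to $P$. To identify their contracted ends, we delete these edges temporarily from a connectivity structure for $G$. Finally we discard the components that miss $T$ and apply (F2). ∎

The case $Z=V$ proves Theorem 2.3. A bag with empty boundary stores a single vertex as its summary.

## 5 The Opening Step

### 5.1 Splitting a Bag

A sparse cut of a bag need not respect its children. Rounding the cut to the children would lose a factor at every level. Instead we split all the bags that it crosses.

**Lemma 5.1.** Let $Y$ be a root that is not a block, and let $F$ be the set of edges crossing a cut of $G[Y]$, with $|F|\le B$. In $\mathrm{poly}$ time we can replace every bag $Z$ in the tree of $Y$ by the components of $G[Z]-F$, at the same level. Each piece satisfies condition 1 with the threshold raised by $2\zeta$, and it has at most $|F|\cdot\mathrm{poly}$ more special children than $Z$.

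*Proof.* Only bags containing both ends of an edge of $F$ change, and there are at most $|F|R$ of them. We treat them in order of increasing level. Let $F_Z$ be the set of edges of $F$ in $G[Z]$.

First sever $\partial Z$. By Lemma 3.1, $M_j[Z]$ is now a union of components of $M_j$. So every witness of a link that is good in $Z$ has load at most $\theta+\zeta$. Next sever $F_Z$ and record the vertices disturbed by this second step. Then restore all objects.

A child of a piece is special if it was special in $Z$, is a piece of a split child, or contains an end of $F_Z$ or a recorded vertex.

Consider the other children of a piece $Z'$. Their designated tethers survived the severing, so they are inside $Z'$ by Lemma 3.1. The witnesses of the links between their ports survived with unchanged loads. Those loads were then within $\zeta$ of the ideal loads in $M_j[Z']$, which are therefore at most $\theta+2\zeta$.

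Finally we update the boundary lists and the connectivity structure of the level, and compute the summary of each piece by Lemma 4.2. ∎

### 5.2 Linking a Root

**Lemma 5.2.** Let $Y$ be a root that is not a block. In $\mathrm{poly}$ time we can split it into blocks that have at most $2|\partial Y|$ ports in total. The splits cut at most $B/(4R)$ edges.

*Proof.* Let $\eta=1/(R\Lambda)$. Apply (F3) to the summary of a current piece, weighting each vertex by its number of boundary edges. If the cut found has ratio at most $\eta/8$, split the piece along it by Lemma 5.1. Otherwise every cut of the summary has ratio $\Omega(\eta/\Lambda)\ge1/q$. By the definition of a summary the piece is then linked, and we make it a block.

Suppose a split cuts $k$ edges and separates $b=a+a'$ boundary edges, where $a\le a'$ and $k\le\eta a/8$. Then $a+k\le3b/4$ and $a'+k\le b$. Since $(3/4)^\eta\le1-\eta/4$,

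$$(a+k)^{1+\eta}+(a'+k)^{1+\eta}\le b^\eta\,(b+2k-\eta a/4)\le b^{1+\eta}.$$

Passing to the components of each side does not increase the left-hand side. So the total boundary of the pieces never exceeds

$$|\partial Y|^{1+\eta}\le|\partial Y|\,e^{1/(4R)}\le|\partial Y|\left(1+\frac1{2R}\right).$$

Each cut edge adds two to this total, and each split cuts at least one edge. All the bounds follow. ∎

We call this *linking* the root, and we declare all the new ports loose.

Every non-leaf bag will be formed with at most $B/2$ boundary edges and $\mathrm{poly}$ special children. In each phase, a vertex takes part in at most one linking. This has four consequences:

- Condition 3(a) holds.
- Over all phases, at most $B/4$ edges are cut on the way from a bag to any one of its pieces. So boundaries stay below $B$.
- For the same reason, the lists of special children keep size $\mathrm{poly}$.
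- In one phase a bag is formed at most once and split at most $B$ times. So the allowed growth of $\theta$ covers all losses of $2\zeta$.

### 5.3 Proof of Theorem 2.1

Call a vertex *touched* if it is prescribed or is an end of an updated edge.

Dissolve every non-leaf bag that contains a touched vertex. There are $O(kR)$ of these, and their surviving children become roots. Declare all ports of their special children loose.

Consider a link between two ports that are not loose. Children containing an end of a boundary edge are special. So either both ports belong to old roots, or both belong to ordinary children of the same dissolved bag $Z$. Since $M_j[Z]\subseteq M_j$, the link is good in $V$ in both cases. Its witnesses have load at most $\theta+\zeta$.

Destroy every block that contains a touched vertex, and permanently remove all objects that use its ports. Declare loose all ports of each root that contains a disturbed vertex. The remaining settled ports keep their tethers. The witnesses of the links between them keep their loads, so these links are good with threshold $\theta+2\zeta$.

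A surviving non-leaf bag $Z$ contains no touched vertex. So no object inside $Z$ has been removed, and the batch changes neither $G[Z]$ nor $\partial Z$. Condition 1 still holds for $Z$.

Apply the updates to $G$ and to the connectivity structures. Then link every root that is not a block. Such a root is a touched leaf or was a special child. In total we spend $k\cdot\mathrm{poly}$ time and create $k\cdot\mathrm{poly}$ loose ports. ∎

## 6 The Halving Step

The step consists of a *closing* phase and a *settling* phase. Both turn sets of ports into bags. The *territory* of a set $A$ of ports is the union of the roots that have more than half of their ports in $A$. Disjoint sets of ports have disjoint territories.

**Lemma 6.1.** Suppose $b$ links of $H$ leave $A$, and let $X$ be the territory of $A$. Then $A$ and the set of ports in $X$ differ in $O(b)$ ports, and $|\partial X|=O(b)$.

*Proof.* Within each root, the ports on which the two sets differ are the smaller side of the partition induced by $A$. By (F4), their number is at most a constant times the number of inner links of that root leaving $A$. An edge of $\partial X$ either is a link leaving $A$ or is incident to one of these ports. ∎

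Let $u$ be the number of loose ports at the start of the step.

### 6.1 Closing

An *atom* is a component of $H-U$ that has a neighbor in $U$. At most $du$ links leave the atoms in total. All links within an atom are good. So, in each color, the cores of its designated tethers lie in one $\theta$-strong set.

Atoms may be huge, and we represent them implicitly. Temporarily delete from a connectivity structure for $G$ the boundaries of the roots that have loose ports. Represent each adjacent component formed by other roots as a single node. Together with the ports of the roots that have loose ports, these nodes form a graph of size $O(uB)$. From it we read off the atoms, the links leaving them, and the boundaries of their territories.

We *close* every atom $A$ that has at most $W$ leaving links. Let $X$ be its territory.

1. Sever $\partial X$, record the disturbed vertices, and restore the objects.
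2. Make each component of $G[X]$ a bag whose children are the roots in it. A child is special if it has a port outside $A$, or contains an end of $\partial X$ or a recorded vertex.
3. Declare loose the ports of $A$ outside $X$.
4. Compute the summaries of the new bags by Lemma 4.2, and link them.

Each component in step 2 contains an end of $\partial X$ or a loose port, so we can enumerate the components. By Lemma 6.1, each has $O(W)\le B/2$ boundary edges and $\mathrm{poly}$ special children.

Condition 1 holds as in Lemma 5.1. Before the severing, the witnesses of the links within $A$ have load at most $\theta+\zeta$. Those between ports of ordinary children survive with the same loads, so their ideal loads inside the new bag are at most $\theta+2\zeta$. Condition 2 still holds because the certificate has not changed.

**Lemma 6.2.** Closing takes $u\cdot\mathrm{poly}$ time and leaves at most $C_0u$ loose ports, for an absolute constant $C_0$. Afterwards, consider the settled ports in components of $H$ that contain a loose port. In each color, the cores of their designated tethers lie in at most $du/W$ maximal $\theta$-strong sets.

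*Proof.* By Lemmas 6.1 and 5.2, closing an atom with $b$ leaving links creates $O(b)$ loose ports. Every settled port in question belonged to an atom that was not closed, and there are at most $du/W$ such atoms. ∎

### 6.2 Settling

Now $|U|\le C_0u$. We use the following local flow routine, proved in Appendix A.

**Lemma 6.3.** Consider a graph of degree at most $d$ with edge capacities $\rho$, integer supplies of total $\sigma$, and integer sink capacities. Suppose at most $z$ vertices have sink capacity zero. In $O(\rho(\sigma+z))$ steps we can find a flow, decomposed into unit paths, and a set $S$ such that:

- all supply outside $S$ is routed;
- no vertex of $S$ has spare sink capacity;
- $|S|\le\sigma+z$ and $\delta(S)=O((\sigma+z)/\rho)$.

**Step 1: Tether to settled ports.** Apply Lemma 6.3 to $H$. Each loose port has supply $R$ and sink capacity zero, and each settled port is a sink of capacity one. We obtain a set $P$ with

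$$|P|\le(R+1)|U|,\qquad\delta_H(P)=O(R|U|/\rho).$$

Every loose port outside $P$ has $R$ *candidate* paths, and all candidates end at distinct settled ports. For each color $j$, we choose one candidate of each such port as its tether. The parent is the designated tether of color $j$ at the end of the path.

We make this choice by repeated halving. List the candidates in a depth-first order of their prospective parents, obtained by sorting the ancestor sequences. The candidates that would descend from any fixed tether form an interval of this list.

Pair up consecutive candidates in the list. Also pair up the candidates of each port among themselves. The union of two matchings is bipartite, and we keep one of its two sides. Each port keeps exactly half of its candidates, and an interval with $x$ candidates keeps at most $x/2+1$. After $\log_2R$ repetitions, each port has one candidate and the interval has at most $x/R+2$.

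A tether with $x$ descendants thus gains at most $x/R+2$ new ones. Over $R$ phases it has at most $e(1+2R)\le9R$. This is condition 3(d).

**Step 2: Create cores.** We run the following procedure on each component of $H[P]$.

> **Algorithm 2: Seed($Y$)**
> 1. If $|Y|\le JdQ$, declare $Y$ a *cluster* and return.
> 2. Using a spanning tree, partition $Y$ into connected pieces with between $Q$ and $dQ$ ports. Color the pieces $1,\dots,J$ in cyclic order.
> 3. For each $j$, apply Lemma 6.3 to $H[Y]$. Every port has supply one, and the ports of color $j$ are sinks of capacity $4Jd$. Let $S_j$ be the set returned.
> 4. If $|S_j|>|Y|/(2J)$ for some $j$, recurse on the components of $H[S_j]$ and $H[Y\setminus S_j]$, and return.
> 5. Otherwise make every piece a core of its color, and let $S=\bigcup_jS_j$. Give each loose port of $Y\setminus S$ its $J$ flow paths as tethers. Recurse on the components of $H[S]$.

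Each color has at least $|Y|/(2Jd)$ ports, and at most $|Y|/(4Jd)$ of them are saturated. So $|Y\setminus S_j|\ge|Y|/(4Jd)$. In line 4, both sides therefore have size at most $(1-\frac1{4Jd})|Y|$. In line 5 we have $|S|\le|Y|/2$.

The recursion has depth $O(J\Lambda)$, and a call cuts $O(J|Y|/\rho)$ links. Hence the number of links of $H$ leaving the clusters is

$$O\!\left(\delta_H(P)+\frac{J^2\Lambda|P|}{\rho}\right)=O\!\left(\frac{J^2R\Lambda\,u}{\rho}\right).\tag{1}$$

Each execution of line 5 removes at least half of $Y$ from the recursion. So the sets $Y$ on which it runs have total size at most $2|P|$, and at most $2|P|/Q$ cores are created. A port lies in fewer than $\Lambda$ of these sets. Together with Step 1, this gives conditions 3(b) and 3(c).

Every loose port now has $J$ new tethers or lies in a cluster. We designate the new tethers and remove their ports from $U$.

**Step 3: Add witnesses.** For each link that joins a newly tethered port to a port outside $U$, add a witness in every color. This happens once per phase, so condition 3(e) holds.

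After all these insertions, call a new witness *heavy* if its load exceeds $\theta+\zeta$. Declare both ends of its link loose. All links between the remaining settled ports are good with threshold $\theta+2\zeta$.

A heavy witness has ideal load greater than $\theta$, so it joins two different maximal $\theta$-strong sets. Each of its ends is a new core or lies in one of the sets of Lemma 6.2. By (F5) and $1/\theta\le\tau$, the number of heavy witnesses over all colors is at most

$$\tau\left(\frac{Jdu}{W}+\frac{2(R+1)C_0u}{Q}\right)\le\frac u8,$$

by the choice of $W$ and $Q$. So this step makes at most $u/4$ ports loose.

**Step 4: Form bags.** For each cluster, make every component of its territory a bag, with all children special. The territory has at most $2JdQ\le B/2$ ports. Compute the summaries of these bags and link them.

The new blocks have loose ports, and loose ports of a cluster that lie outside its territory may remain loose. By Lemmas 6.1 and 5.2, the number of ports of these two kinds is at most a constant times (1). By the choice of $\rho$, this is at most $u/4$.

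**Proof of Theorem 2.2.** We have checked that both phases preserve validity. At most $u/4+u/4$ ports are loose at the end. Closing takes $u\cdot\mathrm{poly}$ time by Lemma 6.2. In settling, the flows take $u\cdot\mathrm{poly}$ steps, and we create $u\cdot\mathrm{poly}$ objects and bags at a cost of $\mathrm{poly}$ each. ∎

## 7 Discussion

### 7.1 Weighted Graphs

An edge of integer capacity $w$ can be replaced by $\min(w,c+1)$ parallel edges without changing the small cuts. So Theorems 1.2 and 1.3 hold for arbitrary positive integer capacities.

### 7.2 Applications

A single query of Theorem 1.3 determines every terminal cut of size at most $c$. In particular, in amortized time $|T|^{O(1)}\cdot\mathrm{poly}$ we can find a minimum cut between two given subsets of $T$, or a minimum Steiner cut of $T$, whenever that cut is small. The terminals may change arbitrarily between queries. Since the algorithm is deterministic, later updates may depend on the cuts that it returns.

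### 7.3 Open problems

A deterministic nearly linear time expander decomposition with polylogarithmic loss remains open. Our certificate does not provide one, because the number of colors grows with the size of the cuts that it must handle.

We do not know how to make our bounds worst-case while staying deterministic. This is open even for connectivity [MPY26].

We have made no attempt to optimize the exponents, which are large. It would also be interesting to treat vertex cuts. There a single removed vertex can cross many links, so Lemma 4.1 fails.

## A Details of the Subroutines

### A.1 Proof of Lemma 6.3

Run Dinic's algorithm until no residual path of length at most $\rho$ leads from unrouted supply to spare sink capacity. This takes at most $\rho+1$ blocking flows.

At most $\sigma+z$ vertices have no spare capacity, and each blocking flow examines only these vertices and their neighbors. There are at most $\sigma$ augmentations, each of length at most $\rho$. This gives the time bound, including the decomposition into paths.

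Let $S_i$ be the set of vertices within residual distance $i$ of the unrouted supply. No vertex of $S_\rho$ has spare capacity, so $|S_\rho|\le\sigma+z$. A residual edge leaving $S_i$ goes from distance $i$ to distance $i+1$. Hence, for some $i<\rho$, the number $x$ of residual edges leaving $S_i$ is at most $d(\sigma+z)/\rho$.

Take $S=S_i$. Every other edge of $\partial S$ carries $\rho$ units out of $S$. The net outflow is at most $\sigma$ and the inflow is at most $\rho x$. So there are at most $\sigma/\rho+x$ such edges, and $\delta(S)\le\sigma/\rho+2x$. ∎

### A.2 Summaries from cut covering

Attach $c+1$ pendant edges to each terminal of $K$. Apply cut covering to the line graph, with $X$ the set of pendant edges. Let $E_0$ be the returned set of edges. Contract all edges of $K$ outside $E_0$. The result has at most $|E_0|$ edges and at most $|E_0|+|T|$ vertices.

Suppose a cut with $k\le c$ edges splits $T$ into nonempty sets $T_1$ and $T_2$. Then $E_0$ contains at most $k$ edges that separate, in the line graph, the pendant edges of $T_1$ from those of $T_2$. These edges miss a pendant edge at every terminal. So those among them that belong to $K$ separate $T_1$ from $T_2$, and none of them is contracted. A cut that does not split $T$ is matched by a trivial cut. ∎

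### A.3 Maintaining loads

Pack $k=O(\zeta^{-2}\log|M|)$ forests greedily. Each is a minimum spanning forest, where the key of an edge is the number of earlier forests containing it and ties are broken by the fixed order. Let $\ell(e)$ be the fraction of the forests that contain $e$.

Thorup [Tho07] shows that, in a graph of edge connectivity $\lambda\ge1$, a greedy packing of at least $6\lambda\zeta^{-2}\ln|E(M)|$ trees satisfies $|\ell(e)-\ell^*(e)|\le\zeta/\lambda$ for all $e$. We apply this to each component with one pendant edge added. This makes $\lambda=1$ and changes no other load.

The update bound is from [TK00, Tho07], and we recall the argument. Delete an edge $e$, and compare the counts after $i$ forests. By induction, no other edge has a smaller count than before. Indeed, an edge with an unchanged count that belonged to the next forest still belongs to it, since the other keys have not decreased. The total increase is at most the old count of $e$, which is at most $i$.

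So at most $i$ keys change for forest $i+1$. The deletion causes $O(k^2)$ updates to the structures of (F1) and changes at most $k$ other loads. An insertion is the reverse of a deletion. ∎
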